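# A converse to the second moment method in minimax testing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Ingster's chi-square lower bound is tight for every pair of composite hypotheses about a Gaussian mean, up to a factor √2 in the noise level. The constant √2 is optimal. This gives a formula, with universal constants, for the detection threshold of an arbitrary set, and hence for minimax and adaptive testing radii in linear inverse problems over arbitrary star-shaped classes. The same formula gives the sample complexity of goodness-of-fit testing against any class of bounded densities. We also prove the necessity half of Kahane's conjecture on Gaussian multiplicative chaos, and we address a question of Schluttenhofer and Johannes on unknown ill-posedness.

## 1. Introduction

Let $Z$ be a standard Gaussian sequence and $P_\mu$ the law of $\mu+Z$. Write $Pf=\int f\,dP$ and $P_\pi=\int P_\mu\,d\pi(\mu)$. Tests may be randomized. For nonempty $T_0,T_1\subset\ell^2$, the minimax risk is
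$$R(T_0,T_1)=\inf_\phi\Big[\sup_{\nu\in T_0}P_\nu\phi+\sup_{\mu\in T_1}P_\mu(1-\phi)\Big].$$
Let $\beta_\alpha(T_0,T_1)$ be the smallest worst-case type II error among tests of level $\alpha$. Define
$$\mathcal E(T_0,T_1)=\inf_{\pi_0,\pi_1}\big(1+\chi^2(P_{\pi_1}\|P_{\pi_0})\big),$$
where $\pi_i$ ranges over finitely supported priors on $T_i$. We omit $T_0$ when it is $\{0\}$. In that case
$$\mathcal E(T)=\inf_\pi \mathbb E\,e^{\langle\mu,\mu'\rangle},\qquad \mu,\mu'\text{ independent with law }\pi .$$
The second moment method [IS, Ts] is the bound
$$R\ \ge\ \max\Big\{1-\tfrac12\sqrt{\mathcal E-1},\ \frac1{2\mathcal E}\Big\}.\tag{1}$$

### Previous results

Matching upper bounds have been found one family at a time. Examples are ellipsoids and $\ell^p$-bodies [IS, Ba], adaptation to smoothness [Sp], inverse problems [ISS], noisy operators [MS, Kr, SJ], combinatorial classes [ABDL], cones [WWG], and quadratically convex orthosymmetric sets [Ne]. Jia and Polyanskiy [JP] point out that estimation has a general theory of minimax rates, while testing rates are still obtained largely ad hoc.

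The closest work is by Abdalla, Paouris and Vershynin [APV]. They introduce, up to an equivalent choice of norm,
$$\kappa(T)=\inf_\pi\|\langle\mu,\mu'\rangle\|_{\psi_1},\qquad \|V\|_{\psi_1}=\inf\{u>0:\mathbb Ee^{|V|/u}\le2\}.$$
For subsets of the sphere they show that the detection threshold is at least of order $\kappa(T)^{-1/2}$. They prove a matching upper bound under a regularity assumption which ensures that a coordinate counting test works. They leave arbitrary sets, and a geometric description of $\kappa$, open.

The obstacle to a converse of (1) is that a second moment can be large because of rare events. Nagda and Wein [NW] overcome this obstacle in a computational setting, under two additional assumptions on the alternative. Perry, Wein and Bandeira [PWB] observe that in many models the second moment method is loose by exactly √2.

### New results

**Theorem 1.** Let $T_0,T_1\subset\ell^2$ be arbitrary nonempty sets, let $\mathcal E=\mathcal E(T_0,T_1)$, and let $\alpha\in(0,1)$.

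(a) For every real $m>2$,
$$\beta_\alpha(\sqrt m\,T_0,\sqrt m\,T_1)\le(\alpha\mathcal E)^{-(m-2)/2},\qquad R(\sqrt m\,T_0,\sqrt m\,T_1)\le2\,\mathcal E^{-(1-2/m)}.$$

(b) At the endpoint,
$$\beta_\alpha(\sqrt2\,T_0,\sqrt2\,T_1)\le\tfrac12+(\alpha\mathcal E)^{-1/2}.$$

(c) Both $\sqrt2$ and $\frac12$ are optimal. There are sets $T_N$ with $\mathcal E(T_N)\to\infty$, such that $R(rT_N)\to1$ for $1\le r<\sqrt2$ and $R(\sqrt2\,T_N)\to\frac12$.

So for any sequence of problems, bounded $\mathcal E$ rules out consistent testing, and $\mathcal E\to\infty$ gives consistent testing once the noise is divided by any constant larger than √2.

For $S\subset\ell^2$, let $d_k(S)$ be the Hilbert–Schmidt distance from $0$ to the convex hull of $\{\mu^{\otimes k}:\mu\in S\}$, with $d_k(\emptyset)=\infty$. Put
$$\Delta(T)=\sup_{T=S_1\cup S_2\cup\cdots}\ \inf_{k\ge1}\Big(\frac{d_k(S_k)^2}{k!}\Big)^{1/k}.$$

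**Theorem 2.** Let $T\subset\ell^2$ be any nonempty set, $\kappa=\kappa(T)$ and $r>0$.

(a) We have $R(rT)\le2^{3/2-r^2\kappa/8}$. If $r^2\kappa<1$, then $R(rT)\ge1-\frac12r\sqrt\kappa$. Hence
$$\kappa^{-1/2}\ \le\ \inf\{r:R(rT)\le\tfrac12\}\ \le\ \sqrt{20}\,\kappa^{-1/2}.$$

(b) We have $\Delta(T)/4\le\kappa\le12\,\Delta(T)$.

Part (a) removes the regularity assumption from the worst-case theorem of [APV]. Part (b) describes $\kappa$ without priors: a set is detectable when it splits into pieces, the $k$-th of which is sufficiently separated from the origin by one homogeneous polynomial of degree $k$.

The next result concerns a fixed prior. Put $K_n(y,y')=\sum_{j\le n}y_jy'_j$.

**Theorem 3.** Let $\pi$ be any Borel probability measure on $\mathbb R^{\mathbb N}$.

(a) Let $\alpha,\eta\in(0,1)$, and suppose that $P_0(A)\le\alpha$ implies $P_\pi(A)\le\eta$. Then there is a set $D$ with $\pi(D)\ge1-8\eta$ and
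$$\sup_n\iint_{D\times D}e^{K_n/2}\,d\pi\,d\pi\le64/\alpha .$$

(b) If $P_\pi\ll P_0$, there is a probability measure $\pi'$ equivalent to $\pi$ such that $K_n$ converges in $L^2(\pi'\otimes\pi')$ to a kernel $K$, and
$$\iint e^{K/2}\,d\pi'\,d\pi'<\infty .\tag{2}$$

By (a), whenever contiguity holds, the second moment method proves it at a signal smaller by √2, after conditioning on the signal alone. So the gaps observed in [PWB] are the largest possible.

The condition $P_\pi\ll P_0$ is equivalent to the existence of a subcritical Gaussian multiplicative chaos with covariance $K$ and mean measure $\pi$ [Sh]. Kahane conjectured that existence is equivalent to (2); see [Ka] and the formulation in [Sh, Section 1]. Sato and Tamashiro [ST] disproved sufficiency. The strongest general necessary condition I know is Shamov's: $K$ has all polynomial moments under an equivalent measure [Sh]. Part (b) proves necessity with Kahane's constant. The constant is optimal, since log-correlated chaos on $[0,1]^d$ exists for all $\gamma^2<2d$, while no nonzero measure there has finite Riesz $d$-energy.

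**Theorem 4.** Let $P$ be any probability measure and $B\ge1$. Let $\mathcal G$ be any nonempty class of functions with $Pg=0$ and $-1\le g\le B$. Let $R_n$ be the minimax risk for testing $P$ against $\{(1+g)P:g\in\mathcal G\}$ from $n$ independent observations. With $\kappa=\kappa(\mathcal G)$ computed in $L^2(P)$,
$$R_n\le2^{\,2-n\kappa/(4(B+2)^2)},\qquad\text{and}\qquad R_n\ge1-\tfrac12\sqrt{n\kappa}\ \text{ if }n\kappa<1 .$$

Thus density testing and white noise testing have the same sample complexity, up to constants depending on $B$, for every bounded class. No smoothness is needed.

Section 7 treats inverse problems, including the unknown-operator model of [SJ].

## 2. The smoothing lemma

Suppose a statistic $f$ has a small second moment under the null and a large mean under the alternative. Its mean may come from rare events, so $f$ need not give a test. We square $f$ and average it over added noise. The result is large with high probability under the alternative, and no variance bound under the alternative is needed.

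Let $\varphi$ and $\Phi$ be the standard normal density and distribution function. We use two classical inequalities for standard Gaussian vectors in $\mathbb R^n$.

**Reverse hypercontractivity** [Bo2]. Let $W=\rho Z+\sqrt{1-\rho^2}Z'$, with $Z,Z'$ independent. If $q<0<p<1$ and $\rho^2\le(1-p)/(1-q)$, then for $h\ge0$,
$$\|\mathbb E[h(W)\mid Z]\|_q\ge\|h(W)\|_p .$$

**Isoperimetry** [Bo1]. If $u$ is 1-Lipschitz and $F(t)=\mathbb P(u(Z)\le t)$, then $\Phi^{-1}(F(t))-t$ is nondecreasing in $t$.

Reverse hypercontractivity was used to prove information-theoretic converses in [LHV].

**Lemma 5.** Let $m\ge2$, and let $f:\mathbb R^n\to\mathbb R$ be square integrable under every $P_\mu$. Define
$$G(s)=\mathbb E\,f\big(s/\sqrt m+\sqrt{1-1/m}\,Z'\big)^2 .$$
Then $P_{\sqrt m\nu}G=P_\nu f^2$ for all $\nu$. If $\ell,M>0$ and $(P_\mu|f|)^2\ge M\ell$, then
$$P_{\sqrt m\mu}(G<\ell)\le\begin{cases}M^{-(m-2)/2},&m>2,\\[2pt] \frac12+M^{-1/2},&m=2.\end{cases}$$

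*Proof.* Put $S=\sqrt m\mu+Z$ and $W=Z/\sqrt m+\sqrt{1-1/m}\,Z'$. Then
$$G(S)=\mathbb E[f(\mu+W)^2\mid Z].$$
Taking expectations proves the first claim.

*The case $m>2$.* Apply reverse hypercontractivity with $\rho^2=1/m$, $p=1/2$ and $q=1-m/2$. It gives $\|G(S)\|_q\ge(P_\mu|f|)^2\ge M\ell$. Since $q<0$, this says $\mathbb EG(S)^q\le(M\ell)^q$. Markov's inequality gives $\mathbb P(G(S)<\ell)\le M^q$.

*The case $m=2$.* Define
$$A=\{z:G(\sqrt2\mu+z)<\ell\},\qquad \beta=\mathbb P(Z\in A),\qquad h(w)=\mathbb P(Z\in A\mid W=w).$$
We may assume $\beta>\frac12$ and $M>4$. Since $h(w)=P_w(\sqrt2A)$, the function $h$ is positive. By Cauchy–Schwarz,
$$M\ell\le\mathbb E[f(\mu+W)^2h(W)]\ \mathbb E\frac1{h(W)}=\mathbb E[G(S)1_A(Z)]\ \mathbb E\frac1{h(W)}\le\ell\,\mathbb E\frac1{h(W)}.\tag{3}$$
In particular $\beta<1$.

We show that the last expectation is largest when $A$ is a half-space. This is a case of Borell's rearrangement principle [Bo3], and we include a proof. By the Neyman–Pearson lemma for $P_w$ against $P_{w'}$, the function $u=\Phi^{-1}\circ h$ is 1-Lipschitz. Let $F$ be the distribution function of $u(W)$. Put $a=\sqrt2\,\Phi^{-1}(\beta)>0$ and $F_a(t)=\Phi(t-a)$.

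The function $\Phi$ has mean $\beta$ under both $F$ and $F_a$, so $\int(F-F_a)\varphi=0$. By isoperimetry there is $t_0\in[-\infty,\infty]$ such that $F\le F_a$ to the left of $t_0$ and $F\ge F_a$ to the right. If $t_0$ is infinite, then $F=F_a$. Otherwise
$$\int(F-F_a)\frac{\varphi}{\Phi^2}\le\frac1{\Phi(t_0)^2}\int(F-F_a)\varphi=0 .$$
Now use $1/\Phi(x)=1+\int_x^\infty\varphi/\Phi^2$, and the Mills ratio bound $\varphi(t)/\Phi(t)\le1+|t|$ for $t\le0$. They give
$$\mathbb E\frac1{h(W)}\le\int\frac{\varphi(t-a)}{\Phi(t)}\,dt\le2+\int_{-\infty}^0e^{at}(1+|t|)\,dt=2+\frac1a+\frac1{a^2}.$$
With (3) and $M>4$, this forces $a<1$, and then $M\le4/a^2$. Therefore
$$\beta=\Phi(a/\sqrt2)\le\tfrac12+\frac a{2\sqrt\pi}\le\tfrac12+M^{-1/2}.\qquad\square$$

## 3. Proof of Theorem 1

**Finite hypotheses.** Suppose $T_0$ and $T_1$ are finite. By sufficiency we may work in their span $\mathbb R^n$. Write $L_\pi=dP_\pi/dP_0$. For some $C$, all priors on these sets satisfy
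$$C^{-1}e^{-C|x|}\le L_\pi(x)\le Ce^{C|x|}.$$
Hence $(\pi_0,\pi_1)\mapsto P_0[L_{\pi_1}^2/L_{\pi_0}]$ attains its minimum $\mathcal E$ and may be differentiated under the integral.

At a minimizer put $f=L_{\pi_1}/L_{\pi_0}$. Moving $\pi_1$ towards the point mass at $\mu$ has derivative $2(P_\mu f-\mathcal E)$. Moving $\pi_0$ towards the point mass at $\nu$ has derivative $\mathcal E-P_\nu f^2$. Both derivatives are nonnegative, so
$$P_\mu f\ge\mathcal E\quad(\mu\in T_1),\qquad P_\nu f^2\le\mathcal E\quad(\nu\in T_0).\tag{4}$$
Form $G$ as in Lemma 5 and reject when $G\ge\ell:=\mathcal E/\alpha$. By Markov's inequality the test has level $\alpha$ on $\sqrt m\,T_0$. Lemma 5 with $M=\alpha\mathcal E$ gives the type II bounds in (a) and (b).

**Arbitrary hypotheses.** The tests form a weak-* compact subset of $L^\infty(P_0)$. Since $P_\mu\ll P_0$ for $\mu\in\ell^2$, each required bound on an error probability defines a closed set of tests. Passing to finite subsets of $T_0,T_1$ can only increase $\mathcal E$. So every finite collection of these bounds can be met, and by compactness all can be met at once.

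The bound on $R$ is trivial if $\mathcal E=1$. Otherwise take $\alpha=\mathcal E^{-(1-2/m)}$.

**Sharpness.** Let $T_N=\{be_1,\dots,be_N\}$ with $b^2=\log N+\log\log N$. Then $\mathcal E(T_N)=1+(e^{b^2}-1)/N\to\infty$.

Fix $r\in[1,\sqrt2]$, and put $a=rb$ and $z=\sqrt{2\log N}$. The likelihood ratio of the uniform prior on $rT_N$ is at least
$$\tilde L=N^{-1}\sum_{i\le N}e^{ax_i-a^2/2}\,1\{x_i\le z\}.$$
Under $P_0$, the variable $\tilde L$ has mean $\Phi(z-a)$. Its variance is at most
$$N^{-1}e^{a^2}\Phi(z-2a)\le\frac{e^{-(z-a)^2}}{2a-z}\to0 .$$
Thus $R(rT_N)\ge P_0\min(1,\tilde L)\ge\Phi(z-a)-o(1)$. This tends to $1$ for $r<\sqrt2$ and to $\frac12$ for $r=\sqrt2$. Part (b) gives the matching upper bound at $r=\sqrt2$. $\square$

## 4. Proof of Theorem 2

**(a)** Fix a prior, and put $V=\langle\mu,\mu'\rangle$ and $u=\|V\|_{\psi_1}$.

If $r^2u\le1$, Jensen's inequality gives $\mathbb Ee^{r^2V}\le2^{r^2u}\le1+r^2u$. Taking the infimum over priors and using (1) proves the lower bound.

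All moments $\mathbb EV^k=\|\mathbb E\mu^{\otimes k}\|^2$ are nonnegative. So if $r^2u\ge1$,
$$\mathbb Ee^{r^2V}\ge\mathbb E\cosh(r^2V)\ge\tfrac12\mathbb Ee^{r^2|V|}\ge2^{r^2u-1}.$$
If $r^2u<1$, the same conclusion holds because $\mathbb Ee^{r^2V}\ge1$. Hence
$$\mathcal E(rT)\ge2^{r^2\kappa-1}\qquad(r>0).\tag{5}$$
Theorem 1 with $m=4$ now gives $R(rT)\le2\,\mathcal E(rT/2)^{-1/2}\le2^{3/2-r^2\kappa/8}$.

**(b)** Take a cover of $T$ with $d_k(S_k)^2\ge k!\,v^k$ for all $k$. Any prior has $\pi(S_k)\ge2^{-k}$ for some $k$. For that $k$,
$$k!\,u^k\ge\mathbb E|V|^k\ge\Big\|\int_{S_k}\mu^{\otimes k}d\pi\Big\|^2\ge4^{-k}k!\,v^k .$$
This proves $\kappa\ge\Delta/4$.

For the other direction assume $\kappa>0$ and put $r^2=3/\kappa$, so that $\mathcal E(rT)\ge4$ by (5). In the Hilbert space $\bigoplus_{k\ge0}(\ell^2)^{\otimes k}$, let $e(\mu)=\big((r\mu)^{\otimes k}/\sqrt{k!}\big)_k$. Then $\langle e(\mu),e(\mu')\rangle=e^{r^2\langle\mu,\mu'\rangle}$.

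The point $\Psi$ of least norm in the closed convex hull of $e(T)$ has $\|\Psi\|^2=\mathcal E(rT)$. So $a=\Psi/\|\Psi\|^2$ satisfies $\|a\|\le\frac12$, and $\langle a,e(\mu)\rangle\ge1$ for all $\mu\in T$. The term of degree zero is at most $\frac12$. Therefore the sets
$$S_k=\{\mu\in T:\langle a_k,(r\mu)^{\otimes k}\rangle\ge2^{-k-1}\sqrt{k!}\},\qquad k\ge1,$$
cover $T$. Since $\|a_k\|\le\frac12$, we have $d_k(S_k)\ge(2r)^{-k}\sqrt{k!}$. Thus $\Delta\ge1/(4r^2)=\kappa/12$. $\square$

## 5. Proof of Theorem 3

**(a)** We prove a weak-type inequality and then dualize it, in the manner of the Nikishin–Maurey factorization theorems.

Let $\mathcal F$ be the convex set of bounded Borel functions $f\ge0$ that depend on finitely many coordinates and satisfy $P_0f^2\le1$. Put
$$Qf(y)=P_{y/\sqrt2}f,\qquad B_f=\{y:Qf(y)>4/\sqrt\alpha\}.$$
Apply Lemma 5 with $m=2$, $\ell=1/\alpha$ and $M=16$. The event $A=\{G\ge1/\alpha\}$ has $P_0(A)\le\alpha$, and $P_y(A)\ge\frac14$ for every $y\in B_f$. The hypothesis therefore gives $\pi(B_f)\le4\eta$.

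Let $\mathcal W=\{w:0\le w\le1,\ \int w\,d\pi\ge1-4\eta\}$. This is a convex, weak-* compact subset of $L^\infty(\pi)$. The map $(w,f)\mapsto\int w\,Qf\,d\pi$ is affine in each variable and continuous in $w$. Under these conditions the minimum over $w$ and the supremum over $f$ may be exchanged [Fa]. Choosing $w=1-1_{B_f}$ for each $f$, we get
$$\min_{w\in\mathcal W}\sup_{f\in\mathcal F}\int w\,Qf\,d\pi=\sup_{f\in\mathcal F}\min_{w\in\mathcal W}\int w\,Qf\,d\pi\le4/\sqrt\alpha .$$

Take a minimizer $w$ and put $D=\{w\ge\frac12\}$. Then $\pi(D^c)\le8\eta$, and $\int_DQf\,d\pi\le8/\sqrt\alpha$ for all $f\in\mathcal F$.

Let $L_n$ be the $P_0$-density of $\int_DP_{y/\sqrt2}\,d\pi(y)$ on the first $n$ coordinates. The last bound says that $\|L_n\|_{L^2(P_0)}\le8/\sqrt\alpha$. Finally, $\|L_n\|_2^2=\iint_{D\times D}e^{K_n/2}\,d\pi\,d\pi$.

**(b)** By absolute continuity, the hypothesis of (a) holds for every $\eta$ with a suitable $\alpha$. We obtain sets $D_k$ with $\pi(D_k)\to1$, and constants $C_k\ge1$ that bound the corresponding norms $\|L_n\|_2$ for all $n$.

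Let $\pi'$ be proportional to $\sum_k2^{-k}C_k^{-1}1_{D_k}\pi$. It is equivalent to $\pi$. By the triangle inequality, the densities $L_n'$ formed from $\pi'$ satisfy
$$\iint e^{K_n/2}\,d\pi'\,d\pi'=\|L_n'\|_2^2\le C^2\qquad\text{for all }n.\tag{6}$$

Cauchy–Schwarz applied to $P_0[x_j^2L_n']$ shows that each $y_j$ is in $L^2(\pi')$. Put $\Gamma_{ij}=\int y_iy_j\,d\pi'$ and $s_n=\sum_{i,j\le n}\Gamma_{ij}^2$. The polynomial $q(x)=\sum_{i,j\le n}\Gamma_{ij}(x_ix_j-\delta_{ij})$ has $P_0q^2=2s_n$ and $P_0[qL_n']=s_n/2$. Hence $s_n\le8C^2$. For $l<n$,
$$\|K_n-K_l\|^2_{L^2(\pi'\otimes\pi')}=\sum_{l<i,j\le n}\Gamma_{ij}^2 ,$$
so $K_n$ converges to some $K$. Fatou's lemma along an almost everywhere convergent subsequence turns (6) into (2). $\square$

## 6. Proof of Theorem 4

For a prior on $\mathcal G$, put $V=\langle g,g'\rangle$, and note that $V\ge-1$. The likelihood ratio has second moment $\mathbb E(1+V)^n\le\mathbb Ee^{nV}$. The lower bound follows as in Section 4.

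For the upper bound, put $c=1/(B+2)$. We add noise with the Markov kernel
$$\mathsf N(s,\cdot)=c\,\delta_s+(1-c)P .$$
It fixes $P$, and it maps $(1+g)P$ to $Q=(1+cg)P$.

**A reverse hypercontractive inequality.** Let $(S_i,X_i)$ be independent pairs with $S_i\sim(1+g)P$ and $X_i\sim\mathsf N(S_i,\cdot)$. We claim that for bounded $f,w\ge0$,
$$\mathbb E[f(X)^2w(S)^2]\ge(\mathbb Ef(X))^2(\mathbb Ew(S))^2 .\tag{7}$$
This is an inequality of the type proved in [MOS]. Here is a direct proof.

Take $n=1$ and normalize $Qf^2=1$. Since $1+cB=2(1-c)$, we have $\mathsf N(s,\cdot)\ge Q/2$. So $\mathsf N'=2\mathsf N-Q$ is a Markov kernel, and it also maps $(1+g)P$ to $Q$. Use Jensen's inequality and then the identity $(1+x^2)(5-4x+x^2)=4+(x-1)^4$:
$$\mathbb E\frac1{\mathsf Nf^2(S)}=\mathbb E\frac2{1+\mathsf N'f^2(S)}\le Q\frac2{1+f^2}\le Q\frac{5-4f+f^2}2=3-2Qf\le\frac1{(Qf)^2}.$$
Cauchy–Schwarz gives $(\mathbb Ew)^2\le\mathbb E[w^2\,\mathsf Nf^2]\;\mathbb E[1/\mathsf Nf^2]$, which proves (7) for $n=1$. For general $n$, apply this case to the last pair conditionally on the others, and use induction.

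**The test.** By compactness, as in Section 3, we may assume that $\mathcal G$ is finite. Choose a prior minimizing $\mathbb E(1+c^2V)^n$, and call the minimum $\mathcal E_n\ge1$. Let
$$f(x)=\int\prod_{i\le n}(1+cg(x_i))\,d\pi(g).$$
Then $P^{\otimes n}f^2=\mathcal E_n$. As in (4), $\mathbb Ef(X)\ge\mathcal E_n$ under every alternative.

Put $G=\mathsf N^{\otimes n}f^2$ and reject when $G\ge\mathcal E_n^{3/2}$. The type I error is at most $\mathcal E_n^{-1/2}$. Apply (7) with $w$ the indicator of acceptance. The type II error $\beta$ satisfies $\mathcal E_n^2\beta^2\le\mathcal E_n^{3/2}\beta$. Thus $R_n\le2\mathcal E_n^{-1/2}$.

Finally, $|c^2V|\le1$, and $e^{nx/2}\le1+(1+x)^n$ for $|x|\le1$. By (5),
$$2\mathcal E_n\ge1+\mathcal E_n\ge2^{nc^2\kappa/2-1},$$
which gives the stated bound. $\square$

## 7. Inverse problems

### 7.1 Minimax and adaptive radii

We observe $A\delta+\varepsilon Z$ and test $\delta=0$. Heteroscedastic noise can be absorbed into $A$. Consider any family of models indexed by $i$. Model $i$ consists of a set $\Theta_i$, star-shaped about $0$ in a normed space, a linear operator $A_i$ into $\ell^2$, and a target radius $\rho_i>0$. Define
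$$T_u=\bigcup_i\{A_i\delta:\delta\in\Theta_i,\ \|\delta\|\ge u\rho_i\},\qquad u_*=\inf\{u>0:\kappa(T_u)\ge\varepsilon^2\}.$$
We use the conventions $\kappa(\emptyset)=\infty$ and $R(\emptyset)=0$.

**Corollary 6.** If $0<u_*<\infty$ and $0<c<1<C$, then
$$R(T_{cu_*}/\varepsilon)\ge1-c/2,\qquad R(T_{Cu_*}/\varepsilon)\le2^{3/2-C^2/8}.$$

*Proof.* For $a\ge1$ we have $T_{au}\subset aT_u$. So $\kappa(T_u)/u^2$ is nondecreasing. Hence $\kappa(T_{cu_*})\le c^2\varepsilon^2$ and $\kappa(T_{Cu_*})\ge C^2\varepsilon^2$. Apply Theorem 2. $\square$

For one model with $\rho_1=1$, the number $u_*$ is the minimax radius of testing. If the $\rho_i$ are the individual minimax radii, then $u_*$ is the uniform price of adaptation, up to universal constants.

### 7.2 A noisy operator

The model of [SJ] has independent observations
$$Y_j\sim N(\lambda_j\theta_j,\varepsilon_j^2),\qquad X_j\sim N(\lambda_j,\sigma_j^2).$$
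Take $j\le N$, with $N$ arbitrary. The null hypothesis is $\theta=\theta^\circ$ with $\lambda$ unrestricted; restricted nulls are covered directly by Theorem 1. The alternative is any nonempty set of pairs $(\theta,\lambda)$. Put
$$\tau_j^2=\varepsilon_j^2+(\theta_j^\circ\sigma_j)^2,\qquad U_j=\frac1{\tau_j}\Big(\frac{\theta_j^\circ\sigma_j}{\varepsilon_j}Y_j+\frac{\varepsilon_j}{\sigma_j}X_j\Big),\qquad \mu_j=\frac{\lambda_j(\theta_j-\theta_j^\circ)}{\tau_j}.$$
For a finitely supported prior $\pi$ on the alternative, let $\Xi_\pi(U)=\mathbb E[e^{\langle\mu,\mu'\rangle}\mid U]$, where $\mu,\mu'$ are independent draws from the posterior given $U$. Put $\mathcal H=\inf_\pi\big(\mathbb E\sqrt{\Xi_\pi(U)}\big)^2$.

**Corollary 7.** The minimax risk at noise levels $(\varepsilon,\sigma)$ is at least $1/(2\mathcal H)$. At noise levels $(\varepsilon/2,\sigma/2)$ it is at most $2/\sqrt{\mathcal H}$.

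*Proof.* Put $D_j=(Y_j-\theta_j^\circ X_j)/\tau_j$. The vector $(D,U)$ is equivalent to the data and has identity covariance, and $D$ has mean $\mu$. Under the null, $D$ has mean zero and the mean of $U$ is arbitrary.

Let $p$ be the density of $U$ under $\pi$, and let $q$ be its density under a null prior. By Cauchy–Schwarz,
$$1+\chi^2=\int\frac{p^2\,\Xi_\pi}q\ge\Big(\int p\sqrt{\Xi_\pi}\Big)^2 .$$
So $\mathcal E\ge\mathcal H$, and Theorem 1 with $m=4$ gives the upper bound.

For the lower bound, choose the null prior with $q=p$, and apply $1-\mathrm{TV}\ge1/(2(1+\chi^2))$ conditionally on $U$. The risk is at least $\mathbb E[1/(2\Xi_\pi)]$. By Jensen's inequality this is at least $\frac12(\mathbb E\sqrt{\Xi_\pi})^{-2}$. $\square$

### 7.3 Unknown ill-posedness

Corollary 7 suggests that features of the operator which the data reveal should cost nothing. The paper [SJ] ends by asking for the optimal rate when the smoothness is known, the ill-posedness is unknown, and the operator noise dominates. We answer this in their polynomial setting, when the null is not smoother than the alternatives.

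Let $j$ range over $\mathbb N$, with $\varepsilon_j=\varepsilon$ and $\sigma_j=\sigma$ in $(0,\frac12]$. Let $\theta_j^\circ=j^{-t}$ with $t>\frac12$. Fix $s>0$, $d>1$ and $I=[p_1,p_2]\subset(0,\infty)$. Define
$$\Theta=\Big\{\delta:\sum_{j>k}\delta_j^2\le k^{-2s}\text{ for all }k\ge1\Big\},\qquad\Lambda_p=\{\lambda:d^{-1}\le j^p|\lambda_j|\le d\text{ for all }j\},$$
$$\Sigma_k(p)=\Big(\sum_{j\le k}j^{4p}\tau_j^4\Big)^{1/2},\qquad\rho_p^2=\min_k\max\{k^{-2s},\Sigma_k(p)\}.$$
Up to constants, $\rho_p$ is the radius attained in [SJ] for known $p$. When $p>t-\frac14$,
$$\rho_p\asymp\varepsilon^{4s/(4s+4p+1)}\vee\sigma^{4s/(4s+4(p-t)+1)}.$$

**Proposition 8.** For each $\alpha\in(0,1)$ there are $C,c,\sigma_0>0$, depending only on $\alpha,s,t,d,I$, with the following properties.

(a) If $\sigma\le\sigma_0$, a single test has level $\alpha$ for every $\lambda$, and has type II error at most $\alpha$ whenever $p\in I$, $\lambda\in\Lambda_p$, $\theta-\theta^\circ\in\Theta$ and $\|\theta-\theta^\circ\|\ge C\rho_p$.

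(b) If $t\le s+\frac12$, the minimax risk at separation $c\rho_p$ is at least $1-\alpha$, even when $p\in I$ is known and $\lambda\in\Lambda_p$ under both hypotheses.

So adaptation to $p$ is free. This also corrects the claim in [SJ] that it must cost a $\log\log$ factor. Their lower-bound proofs treat $Y-\theta^\circ X$ as sufficient, which discards $U$. We do not use those bounds.

*Proof of (a).* By adding and subtracting independent $N(0,\sigma^2)$ noise, split $X$ into independent copies $X^+$ and $X^-$ with variance $2\sigma^2$. Let $J=\lceil\sigma^{-1/(2p_2)}\rceil$, and let $\hat p$ be the point of $I$ nearest to $-\log|X_J^-|/\log J$.

For $\lambda\in\Lambda_p$ we have $|\lambda_J|\gtrsim\sqrt\sigma$. So with probability $1-O(\sigma)$, the ratio $|X_J^-/\lambda_J|$ lies in $[\frac12,2]$. On this event $|\hat p-p|\le\log(2d)/\log J$.

Since $\Sigma_k(p)\ge\sigma^2$, the minimum defining $\rho_p$ is attained at some $k\le k_0=\lceil\sigma^{-1/s}\rceil$, for every $p$. On the event above, $j^{\hat p}\asymp j^p$ uniformly for $j\le k_0$. Hence $\rho_{\hat p}\asymp\rho_p$.

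Let $\hat k\le k_0$ be a minimizer for $\hat p$, and put $v_j=\varepsilon^2+2\sigma^2j^{-2t}$. Define
$$H=\sum_{j\le\hat k}j^{2\hat p}\big((Y_j-\theta_j^\circ X_j^+)^2-v_j\big),\qquad\omega=\Big(\sum_{j\le\hat k}j^{4\hat p}v_j^2\Big)^{1/2}\le2\rho_{\hat p}^2 .$$
Reject when $H>\omega\sqrt{2/\alpha}$. Write $\delta=\theta-\theta^\circ$. Given $X^-$, the statistic $H$ has mean $b=\sum_{j\le\hat k}j^{2\hat p}\lambda_j^2\delta_j^2$ and variance at most $2\omega^2+4\omega b$. Chebyshev's inequality gives level $\alpha$.

Under the alternative, on the event above, $b\gtrsim\|\delta\|^2-\rho_{\hat p}^2$. So $b/\omega\gtrsim C^2$ for large $C$, and Chebyshev's inequality bounds the type II error.

*Proof of (b).* Let $k$ be the least integer with $\Sigma_k(p)\ge k^{-2s}$. Then $k\ge2$ and $\rho_p\le(k-1)^{-s}\lesssim k^{-s}$. By the triangle inequality, at least one of the following holds for a vector $w\in\mathbb R^k$:

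1. $\varepsilon^2\|w\|\ge k^{-2s}/2$, where $w_j=j^{2p}$.
2. $\sigma^2\|w\|\ge k^{-2s}/2$, where $w_j=j^{2(p-t)}$.

For a small $c_1>0$, put $h_j=c_1k^{-s}w_j/\|w\|$ for $j\le k$, and $h_j=0$ otherwise. Let $\xi_j$ be independent uniform signs. Under the null take $\lambda_j=j^{-p}$.

In case 1, keep $\lambda$ and set $\theta_j=\theta_j^\circ+\xi_jh_j$. Only $Y_j$ moves, by $b_j=j^{-p}h_j/\varepsilon$ standard deviations.

In case 2, set
$$\lambda_j=j^{-p}(1+\xi_jj^th_j),\qquad\theta_j=\theta_j^\circ/(1+\xi_jj^th_j).$$
Since $\|w\|^2\gtrsim jw_j^2$ and $t\le s+\frac12$, we have $j^th_j\lesssim c_1k^{-s}j^{t-1/2}\le c_1$. So $\lambda\in\Lambda_p$ for small $c_1$. Only $X_j$ moves, by $b_j=j^{t-p}h_j/\sigma$ standard deviations.

In both cases $\theta-\theta^\circ$ is supported on $j\le k$, and its norm lies between $c_1k^{-s}/2$ and $2c_1k^{-s}$. It therefore belongs to $\Theta$ and has norm at least $c\rho_p$. Also $\sum b_j^4\le4c_1^4$, so
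$$1+\chi^2=\prod_j\cosh(b_j^2)\le e^{2c_1^4}.$$
Choose $c_1$ small and use $\mathrm{TV}\le\frac12\sqrt{\chi^2}$. $\square$
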